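\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Pj}{\mathbb{P}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Hc}{\check H}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\FillRad}{FillRad}
\def\<{\langle}
\def\>{\rangle}

\begin{document}
\title{Large scale rigidity of submanifolds\\ in low codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The general results on deformations of Euclidean submanifolds in low
codimension describe them only along the pieces of an open dense subset.
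We prove a global theorem for any two smooth isometric immersions of an
$n$-manifold with codimensions $p+q<n$, and hence for any infinitesimal
bending in codimension $p<n/2$. It implies that a closed submanifold
cannot be crumpled in this range, that a uniform limit of such
deformations still preserves lengths in $n-p-q$ directions, and that
Tompkins' theorem on flat tori has an extension with no assumption on
the curvature. Examples show that the number $n-p-q$ is optimal for all
$p$ and $q$. For closed real analytic submanifolds, an analytic
deformation extends isometrically to a chain bounded by the submanifold.
\end{abstract}

Two immersions $f\colon M^n\to\R^{n+p}$ and $g\colon M^n\to\R^{n+q}$ form
an \emph{isometric pair in codimensions $(p,q)$} if they induce the same
metric. A map $\tau\colon M^n\to\R^{n+p}$ is an \emph{infinitesimal
bending} of $f$ if $\<f_*X,\tau_*X\>=0$ for all $X\in TM$. It is a
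classical fact, used for instance in \cite{DR}, that $(f+\tau,f-\tau)$ is
then an isometric pair in codimensions $(p,p)$. Immersions and bendings
are assumed to be of class $C^\infty$. The codimension is considered low
when $p+q<n$, which for infinitesimal bendings means $2p<n$.

The global theory in this range starts with Sacksteder \cite{Sa}, who
proved that a compact hypersurface of dimension $n\geq3$ is rigid unless
its totally geodesic points disconnect it. In higher codimension there
are many deformations, since a submanifold inherits those of any larger
submanifold containing it. Dajczer and Gromoll \cite{DG} showed that for
compact $M^n$ with $n\geq 5$ and $p=q=2$ all deformations arise locally
in this way, if certain singularities are allowed. Building on the local
theory of Dajczer and Florit \cite{DF}, Florit and Guimar\~aes \cite{FG}
extended this to $p+q<\min\{5,n\}$. For arbitrary $p+q<n$ they proved
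that the pair either extends or is mutually ruled. Dajczer and Jimenez
\cite{DJ} obtained the corresponding local alternative for infinitesimal
bendings with $2p<n$, and treated compact submanifolds for $p=2$.

These results in higher codimension rest on Moore's flat bilinear forms
\cite{Mo}. They hold along the connected components of an open dense
subset, with no control on the size of the components or of the
extensions. Thus they leave open how much the shape of the submanifold as
a whole can change, and even whether it can be deformed into an
arbitrarily small ball. In class $C^1$ it can, by the theorem of Nash and
Kuiper. The classical obstructions for smooth immersions, due to Tompkins
\cite{To} and to Chern and Kuiper \cite{CK}, require a sign of the
curvature. Our aim is to give an obstruction for all smooth submanifolds
in the whole range of low codimension.
\medskip

For a probability measure $\mu$ with compact support in $M^n$ set
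$$
\bar f=\int f\,d\mu\quad\mbox{and}\quad
\Var_\mu f=\int\|f-\bar f\|^2d\mu .
$$
We say that $\mu$ is \emph{balanced} for the isometric pair $h=(f,g)$ if
$\Var_\mu f=\Var_\mu g$, that is, if the deformation preserves its moment
of inertia. The \emph{balanced hull} of a compact set $K\subset M^n$ is
the compact set
$$
\B(K)=\{(\bar f,\bar g):\mu\mbox{ is balanced and supported in }K\}
\subset\R^{n+p}\times\R^{n+q}.
$$
It contains $h(K)$. Throughout, $\Hc^*$ denotes \v Cech cohomology with
coefficients in $\Z_2$.

\begin{theorem}\label{main}
Let $h=(f,g)$ be an isometric pair of $M^n$ in codimensions $(p,q)$, and
let $K\subset M^n$ be a compact submanifold of dimension $k>p+q$,
possibly with boundary. Then
$$
h^*\colon\Hc^k(\B(K),\B(\partial K))\to\Hc^k(K,\partial K)
$$
vanishes. In particular, if $M^n$ is closed and $p+q<n$, then the cycle
$h(M)$ bounds modulo two in every neighborhood of $\B(M)$.
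\end{theorem}

Following Gromov \cite{Gr}, the \emph{filling radius} $\FillRad(f)$ of an
immersion of a closed manifold is the infimum of the numbers $\rho$ such
that the cycle $f(M)$ bounds modulo two in its open $\rho$-neighborhood
in the ambient space.

\begin{theorem}\label{fill}
Let $f\colon M^n\to\R^{n+p}$ be an isometric immersion of a closed
Riemannian manifold.
\begin{itemize}
\item[(i)] If $p+q<n$, then no isometric immersion
$g\colon M^n\to\R^{n+q}$ has its image in a ball of radius less than
$\FillRad(f)$.
\item[(ii)] If $2p<n$, then every infinitesimal bending $\tau$ of $f$
satisfies $\max\|\tau-f\|\geq\FillRad(f)$.
\end{itemize}
\end{theorem}

Part $(ii)$ says that an infinitesimal bending cannot imitate a dilation.
Both estimates are attained by a round sphere centered at the origin,
with $g=f$ and $\tau=0$. Since a closed embedded hypersurface does not
bound in the complement of a point that it encloses, we have the
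following consequence.

\begin{corollary}
If a closed connected hypersurface of $\R^{n+1}$, $n\geq3$, encloses a
ball of radius $R$, then it has no isometric immersion into a ball of
radius less than $R$ in $\R^{2n-2}$.
\end{corollary}

The next result shows that the rigidity survives uniform limits. No bound
is assumed on the metrics or on any derivative.

\begin{theorem}\label{limit}
Let $(f_j,g_j)$ be isometric pairs of a differentiable manifold $M^n$ in
codimensions $(p,q)$, $p+q<n$, that converge locally uniformly to
$(f,g)$. If $f$ and $g$ are differentiable at $x$, then the quadratic
form
$$
S(X)=\|f_*X\|^2-\|g_*X\|^2,\quad X\in T_xM,
$$
has at most $p+q$ positive and at most $p+q$ negative eigenvalues. Hence
it vanishes on a subspace of dimension $n-p-q$.

Likewise, let $\tau_j$ be infinitesimal bendings of immersions
$f_j\colon M^n\to\R^{n+p}$, $2p<n$, and let $(f_j,\tau_j)$ converge
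locally uniformly to $(f,\tau)$. Then $\<f_*X,\tau_*X\>$ vanishes on a
subspace of dimension $n-2p$ wherever $f$ and $\tau$ are differentiable.
\end{theorem}

A map on $\R^n$ is called \emph{periodic} if it is invariant under a
fixed lattice of rank $n$. Applying Theorem \ref{limit} to $f(jx)/j$ and
$g(jx)/j$ gives the following.

\begin{corollary}\label{tori}
Let $f\colon\R^n\to\R^{n+p}$ be an immersion that is the sum of a linear
map $A$ and a periodic map. If the torus $T^n$ with the metric induced by
$f$ has an isometric immersion into $\R^{n+q}$, then $\rank A\leq p+q$.
In particular, if $A$ is injective then this torus has no isometric
immersion into $\R^{2n-p-1}$.
\end{corollary}

For $p=0$ the metrics are flat, and these statements follow from the
rulings of flat submanifolds. In that case Corollary \ref{tori} is the
theorem of Tompkins \cite{To}, and the impossibility of confining a flat
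disk was proved by Venkataramani, Witten, Kramer and Geroch \cite{VWKG}.

The bounds on the dimension cannot be improved.

\begin{theorem}\label{sharp}
For all $p$, $q$ and $n\geq p+q$ there is a locally uniform limit of
isometric pairs of $\R^n$ in codimensions $(p,q)$ for which $S$ is
semidefinite of rank $p+q$. The same holds for infinitesimal bendings
with rank $2p$. If $p\leq q$, then equality occurs in
Corollary \ref{tori} for $n=p+q$.
\end{theorem}

Theorem \ref{main} does not assert that the deformation extends
isometrically to the filling, and we do not prove this in the smooth
case. For analytic immersions we do obtain such a global extension.

\begin{theorem}\label{analytic}
Let $h=(f,g)$ be a real analytic isometric pair of a closed connected
manifold $M^n$ in codimensions $(p,q)$, $p+q<n$. Then there is a compact
subanalytic set $R$ with $h(M)\subset R\subset\B(M)$, triangulated with
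analytic open simplices, such that:
\begin{itemize}
\item[(i)] The projections $F\colon R\to\R^{n+p}$ and
$G\colon R\to\R^{n+q}$ form an isometric pair on each open simplex.
\item[(ii)] The cycle $h(M)$ bounds modulo two in $R$.
\end{itemize}
\end{theorem}

Thus $(F,G)$ extends $(f,g)$ isometrically to an $(n+1)$-chain with
boundary $h(M)$. For the pair $(f+\tau,f-\tau)$ given by an analytic
infinitesimal bending with $2p<n$, the field $(F-G)/2$ extends $\tau$ as
an infinitesimal bending of the possibly singular map $(F+G)/2$.
\medskip

The proofs do not use the structure theory of flat bilinear forms. We
regard the pair as an isotropic submanifold of a quadric, as S\'evennec
\cite{Se} does for surfaces, and study the sets of points whose tangent
spaces pass through a given point. An estimate modeled on Terracini's
lemma in projective geometry (see \cite{Za}) shows that such a set can
span a large subspace only if the given point lies in a small set. On the
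other hand, the dimension of the span bounds the cohomology of the
balanced hull. The two estimates compensate each other exactly in a Leray
spectral sequence. The last section deals with nonflat ambient spaces.

\section{The associated bundle}

In this section we attach to an isometric pair a bundle of isotropic
subspaces, and estimate how often its fibers meet.
\medskip

Let $V$ be a real vector space of dimension $2n+2+r$ with a nondegenerate
inner product. A subspace is \emph{isotropic} if the inner product
vanishes identically on it. We call a smooth map $H\colon M^n\to V$
\emph{isotropic of excess $r$} if
$$
E_x=\R H(x)+H_*T_xM
$$
is isotropic of dimension $n+1$ for all $x\in M^n$. These subspaces form
a vector bundle $E$. For a compact set $K\subset M^n$ define
$$
Q(K)=\{z\in\conv H(K):\<z,z\>=0\}.
$$

\begin{proposition}\label{lift}
Let $h=(f,g)$ be an isometric pair in codimensions $(p,q)$. Endow
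$V=\R^{n+p}\times\R^{n+q}\times\R^2$ with the quadratic form
$\|y\|^2-\|w\|^2-st$, and set
$$
\Psi(y,w)=(y,w,1,\|y\|^2-\|w\|^2).
$$
Then $H=\Psi\circ h$ is isotropic of excess $p+q$, and $\Psi$ maps
$\B(K)$ homeomorphically onto $Q(K)$.
\end{proposition}

\begin{proof}
We have $\<H,H\>=0$, hence $\<H,H_*X\>=0$, and also
$\<H_*X,H_*X\>=\|f_*X\|^2-\|g_*X\|^2=0$. Since $H$ is an immersion into
the hyperplane $s=1$, we have $\dim E_x=n+1$. The points of $\conv H(K)$
are the vectors $z=\int H\,d\mu$ with $\mu$ a probability measure on $K$,
and
$$
\<z,z\>=\|\bar f\|^2-\|\bar g\|^2-\int(\|f\|^2-\|g\|^2)\,d\mu
=\Var_\mu g-\Var_\mu f.
$$
This vanishes exactly when $\mu$ is balanced, and then
$z=\Psi(\bar f,\bar g)$.
\end{proof}

In the rest of the section $H$ is any isotropic map of excess $r$.

\begin{proposition}\label{deriv}
The derivative at $x$ of any local section of $E$, regarded as a map into
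$V$, takes values in $E_x^\perp$.
\end{proposition}

\begin{proof}
In local coordinates $E$ is spanned by $H$ and the $\partial_iH$, so it
suffices to show that $\partial_i\partial_jH\perp E$. We have
$\<\partial_i\partial_jH,H\>=-\<\partial_jH,\partial_iH\>=0$. Moreover,
$\<\partial_i\partial_jH,\partial_kH\>$ is symmetric in $i,j$ and
skew-symmetric in $j,k$, and therefore vanishes.
\end{proof}

By the dimension of a separable metric space we mean its covering
dimension. We use two standard facts.
\begin{itemize}
\item[(a)] If a $C^\infty$ map has rank at most $d$ at every point of a
set, then the image of that set has zero $(d+1)$-dimensional Hausdorff
measure \cite[3.4.3]{Fe}.
\item[(b)] A separable metric space with zero $(d+1)$-dimensional
Hausdorff measure has dimension at most $d$ \cite[Chapter VII]{HW}.
\end{itemize}

Fix a compact set $K\subset M^n$. For a point $[v]$ of the projective
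space $\Pj(V)$ set
$$
K_v=\{x\in K:v\in E_x\}\quad\mbox{and}\quad L_v=\sum_{x\in K_v}E_x .
$$

\begin{proposition}\label{terr}
For $j\geq0$, the set
$$
Y_j=\{[v]\in\Pj(V):\dim L_v\geq n+1+j\}
$$
has dimension at most $n+r-j$, and it is empty if $j>n+r$.
\end{proposition}

\begin{proof}
Let $Z$ be the set of all
$(v,x_0,\dots,x_j)\in(V\setminus\{0\})\times K^{j+1}$ such that
$$
v\in E_{x_0}\cap\dots\cap E_{x_j}\quad\mbox{and}\quad
\dim(E_{x_0}+\dots+E_{x_j})\geq n+1+j.
$$
Choosing the points one at a time so as to enlarge the sum, we see that
$Y_j$ is the image of $Z$ under $(v,x_0,\dots,x_j)\mapsto[v]$.

Near a given point of $Z$ take local sections $e_s$ of $E$ and indices
$i(s)$, $1\leq s\leq n+1+j$, such that the vectors $e_s(x_{i(s)})$ are
linearly independent. The equations
\begin{equation}\label{eqs}
\<v,e_s(x_{i(s)})\>=0,\quad 1\leq s\leq n+1+j,
\end{equation}
have independent differentials with respect to $v$. Hence, in a
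neighborhood of the point in $V\times M^{j+1}$, they define a smooth
submanifold $N$. It contains all nearby points of $Z$ because the fibers
of $E$ are isotropic.

Let $(\dot v,\dot x_0,\dots,\dot x_j)$ be tangent to $N$ at a point of
$Z$. Since $v\in E_{x_{i(s)}}$, Proposition \ref{deriv} shows that $v$ is
orthogonal to the derivative of $e_s$. Differentiating \eqref{eqs} then
gives
$$
\<\dot v,e_s(x_{i(s)})\>=0\quad\mbox{for all }s.
$$
Thus $v$ and $\dot v$ lie in a fixed subspace of dimension $n+1+r-j$. It
follows that $j\leq n+r$, and that the projection $N\to\Pj(V)$ has rank
at most $n+r-j$ at every point of $Z\cap N$. Countably many such $N$
cover $Z$, so the result follows from (a) and (b).
\end{proof}

\section{Two topological lemmas}

The first lemma is a version of the Vietoris--Begle theorem of the type
due to Sklyarenko. We refer to \cite{Br} for this and for the sheaf
theory used below, and include the short proof.

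\begin{lemma}\label{leray}
Let $X'\subset X$ and $Y$ be compact metric spaces, let
$\pi\colon X\to Y$ be continuous, and set $X_y=\pi^{-1}(y)$ and
$X'_y=X_y\cap X'$. Suppose that for each $b\geq0$ the set
$$
S_b=\{y\in Y:\Hc^b(X_y,X'_y)\neq0\}
$$
has dimension at most $d-b$, and is empty for $b>d$. Then $\Hc^k(X,X')=0$
for $k>d$.
\end{lemma}

\begin{proof}
The Leray spectral sequence converges to $\Hc^*(X,X')$ and has
$E_2^{a,b}=H^a(Y;\mathcal{H}^b)$, where the sheaf $\mathcal{H}^b$ has
stalks $\Hc^b(X_y,X'_y)$. It suffices to show that $E_2^{a,b}=0$ for
$a>\dim S_b$.

The sheaf $\mathcal{H}^b$ is the directed union of its subsheaves
generated by finitely many local sections, and cohomology on a compact
Hausdorff space commutes with direct limits. Each of these subsheaves has
a finite filtration whose quotients are generated by one local section.
Such a quotient is the constant sheaf $\Z_2$ on a locally closed set
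$A\subset S_b$, extended by zero. Its cohomology is $H^a_c(A;\Z_2)$,
which vanishes for $a>\dim A$, and $\dim A\leq\dim S_b$.
\end{proof}

The second lemma is the reason for using the balanced hull.

\begin{lemma}\label{fiber}
Let $C'\subset C$ be compact convex subsets of a subspace $L\subset V$,
where $C'$ may be empty, and let $Q'\subset Q$ be their intersections
with the cone $\<z,z\>=0$. If $L$ has an isotropic subspace $I$ of
codimension $m$, then $\Hc^b(Q,Q')=0$ for $b>m$.
\end{lemma}

\begin{proof}
For $u\in I$ we have $\<z+u,z+u\>=\<z,z\>+2\<z,u\>$, so the quadratic
form is an affine function on each coset of $I$. Hence the restrictions
to $Q$ and to $Q'$ of the projection $\sigma\colon L\to L/I$ have compact
convex fibers. The Vietoris--Begle theorem and the five lemma give
$$
\Hc^b(Q,Q')\cong\Hc^b(\sigma(Q),\sigma(Q')).
$$
A compact pair in $L/I\cong\R^m$ has no cohomology above degree $m$.
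\end{proof}

\section{The global results}

In this section we prove Theorems \ref{main}, \ref{fill}, \ref{limit} and
\ref{analytic}.

\subsection{The smooth case}

By Proposition \ref{lift}, Theorem \ref{main} is a special case of the
following result.

\begin{theorem}\label{general}
Let $H\colon M^n\to V$ be isotropic of excess $r$, and let $K\subset M^n$
be a compact submanifold of dimension $k>r$, possibly with boundary. Then
$H^*\colon\Hc^k(Q(K),Q(\partial K))\to\Hc^k(K,\partial K)$ vanishes.
\end{theorem}

\begin{proof}
The set $Y=Y_0=\{[v]:K_v\neq\emptyset\}$ is compact. Define
\begin{align*}
X&=\{([v],z)\in Y\times V:z\in Q(K_v)\},\\
X'&=\{([v],z)\in Y\times V:z\in Q(K_v\cap\partial K)\}.
\end{align*}
Both sets are compact. Indeed, the condition $v\in E_x$ is closed, and by
Carath\'eodory's theorem only convex combinations of $\dim V+1$ points
are needed.

Let $[v]\in Y$ and write $\dim L_v=n+1+m$. The space $L_v$ contains
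$H(K_v)$, and for any $x\in K_v$ it contains the isotropic subspace $E_x$
with codimension $m$. By Lemma \ref{fiber}, the fiber of $(X,X')$ over
$[v]$ can have cohomology in degree $b$ only if $b\leq m$, that is, only
if $[v]\in Y_b$. Proposition \ref{terr} and Lemma \ref{leray} now give
\begin{equation}\label{van}
\Hc^i(X,X')=0\quad\mbox{for }i>n+r.
\end{equation}

Let $a$ be the generator of $\Hc^1(\Pj(V))$ and let
$\xi\in\Hc^k(Q(K),Q(\partial K))$. Pull back these classes by the two
projections of $X$. Since $n+k>n+r$, we obtain from \eqref{van} that
$a^n\cup\xi=0$ in $\Hc^{n+k}(X,X')$.

Consider the projective bundle $\pi\colon\Pj(E|_K)\to K$. The map
$$
(x,[v])\mapsto([v],H(x))
$$
takes the pair $(\Pj(E|_K),\Pj(E|_{\partial K}))$ into $(X,X')$. Hence
$$
a^n\cup\pi^*H^*\xi=0\quad\mbox{in }
\Hc^{n+k}(\Pj(E|_K),\Pj(E|_{\partial K})).
$$
The fibers of $\pi$ are projective subspaces of $\Pj(V)$ of dimension
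$n$, so $1,a,\dots,a^n$ restrict to a basis of their cohomology. The
Leray--Hirsch theorem yields $H^*\xi=0$.
\end{proof}

\noindent\emph{Proof of Theorem \ref{fill}:}
Suppose that $g(M)$ lies in a closed ball of center $o$ and radius
$\rho$. For any balanced measure $\mu$ we have
$$
\mathrm{dist}(\bar f,f(M))^2\leq\Var_\mu f=\Var_\mu g
\leq\int\|g-o\|^2d\mu\leq\rho^2.
$$
Thus, if $U$ is the open $\rho'$-neighborhood of $f(M)$ with
$\rho'>\rho$, then $f\colon M\to U$ factors through
$h\colon M\to\B(M)$. By Theorem \ref{main} it vanishes on cohomology in
degree $n$, and hence on homology with coefficients in $\Z_2$. This
proves $(i)$.

For $(ii)$ set $\rho=\max\|\tau-f\|$. A measure is balanced for
$(f+\tau,f-\tau)$ if and only if $\int\<f-\bar f,\tau\>\,d\mu=0$. In that
case
$$
\Var_\mu f=\int\<f-\bar f,f-\tau\>\,d\mu\leq\rho\,(\Var_\mu f)^{1/2},
$$
so again $\mathrm{dist}(\bar f,f(M))\leq\rho$. We conclude as before,
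using the map $(y,w)\mapsto(y+w)/2$ on the balanced hull.\qed
\bigskip

\noindent\emph{Proof of Theorem \ref{limit}:}
Write $h_j=(f_j,g_j)$ and $h=(f,g)$. Take coordinates centered at $x$ and
assume $h(0)=0$. After passing to a subsequence we have
$\|h_j-h\|\leq1/j^2$ on a fixed ball. Replacing $h_j(u)$ by the isometric
pair $jh_j(u/j)$, we may therefore assume that $h_j$ converges uniformly
on the closed unit ball to the linear map $h_*$.

Suppose that $S$ is definite on a subspace $P$ of dimension $k=p+q+1$.
Then $h_*$ is injective on $P$, so there is a linear map
$\ell\colon\R^{n+p}\times\R^{n+q}\to P$ such that $\ell\circ h_*$ is the
identity on $P$. Let $K$ be the closed unit ball of $P$, and denote by
$\B_j$ the balanced hull for $h_j$.

We claim that $0\in\ell(\B_j(\partial K))$ for large $j$. Otherwise, for
some small $\epsilon>0$ the map $\ell$ takes $(\B_j(K),\B_j(\partial K))$
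into $(P,\{\|u\|\geq\epsilon\})$. By Theorem \ref{main}, the map
$$
\ell\circ h_j\colon(K,\partial K)\to(P,\{\|u\|\geq\epsilon\})
$$
then vanishes on $\Hc^k$. This is impossible, since it is uniformly close
and hence homotopic to the inclusion.

By the claim there are probability measures $\mu_j$ on $\partial K$,
balanced for $h_j$, with $\int\ell\circ h_j\,d\mu_j=0$. A weak limit
$\mu$ of a subsequence satisfies $\int u\,d\mu=0$ and
$$
\int_{\partial K}S(u)\,d\mu=\Var_\mu f_*-\Var_\mu g_*=0.
$$
This contradicts that $S$ is definite on $P$.

A quadratic form on $\R^n$ with $i_+$ positive and $i_-$ negative
eigenvalues vanishes on a subspace of dimension $n-\max\{i_+,i_-\}$,
which completes the first statement. The second follows by applying the
first to $(f_j+\tau_j,f_j-\tau_j)$.\qed

\subsection{The analytic case}

We identify $\B(M)$ with $Q(M)$ by the map $\Psi$ of Proposition
\ref{lift}, which pulls back the inner product of $V$ to
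$\|dy\|^2-\|dw\|^2$. Call a subset $A\subset M^n$ \emph{rigid} if
$E_x\perp E_{x'}$ for all $x,x'\in A$. Let $R\subset Q(M)$ be the union
of the sets $\conv H(A)$ over all rigid $A$. It contains $H(M)$.
\medskip

\noindent\emph{Proof of Theorem \ref{analytic}:}
By Carath\'eodory's theorem, $R$ is the image under
$$
\sigma(x_0,\dots,x_N,t_0,\dots,t_N)=\sum t_iH(x_i),\quad N=\dim V,
$$
of the compact semianalytic set $D$ on which $\{x_0,\dots,x_N\}$ is
rigid, $t_i\geq0$ and $\sum t_i=1$. Thus $R$ is compact and subanalytic.
By \cite{Hi} it has a subanalytic triangulation whose open simplices are
analytic submanifolds.

Given an open simplex $\Sigma$, stratify $D\cap\sigma^{-1}(\Sigma)$ into
analytic submanifolds. By Sard's theorem, for almost every $z\in\Sigma$
the space $T_z\Sigma$ lies in the image of $\sigma_*$ at some point of
$D$. That image is contained in the isotropic subspace $\sum E_{x_i}$. By
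continuity, $\|dy\|^2=\|dw\|^2$ on all of $\Sigma$. In particular both
projections are immersions of $\Sigma$, and $(i)$ holds.

To prove $(ii)$, consider the analytic map
$$
\Gamma\colon\Pj(E)\to\Pj(V),\quad\Gamma(x,[v])=[v].
$$
Let $W(x,[v])\subset V$ be the image at $(x,v)$ of the differential of
the natural map $E\to V$. It has dimension $\rank\Gamma_*+1$, and
Proposition \ref{deriv} gives $E_x\subset W\subset E_x^\perp$. Therefore
the maximal rank $d$ of $\Gamma$ is at most $n+p+q$, and
\begin{equation}\label{rad}
E_x\subset W\cap W^\perp .
\end{equation}
On the open dense set where the rank is $d$, the subspace $W$ is locally
a function of $\Gamma$, by the constant rank theorem.

Any nonzero coherent ideal on a compact connected real analytic manifold
becomes locally principal after finitely many blowups with smooth centers
\cite{BM}. Apply this to the ideal generated by the $d\times d$ minors of
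$\Gamma_*$. We obtain a closed analytic manifold $\tilde P$ and a map
$\kappa\colon\tilde P\to\Pj(E)$ that restricts to a diffeomorphism
between open dense sets and has degree one modulo two. Dividing the
minors by a local generator shows that $W\circ\kappa$ extends from an
open dense set to an analytic map $\tilde W$ of $\tilde P$ into the
Grassmannian of $(d+1)$-planes. By continuity $\tilde W$ satisfies
\eqref{rad}, and $\Theta=(\Gamma\circ\kappa,\tilde W)$ has rank at most
$d$ everywhere. By (a) and (b), the compact set $Y=\Theta(\tilde P)$ has
dimension at most $n+p+q$.

For any subspace $W$ the set $M_W=\{x:E_x\subset W\cap W^\perp\}$ is
rigid. Hence
$$
X=\{([v],W,z):([v],W)\in Y,\ z\in\conv H(M_W)\}
$$
is a compact subset of $Y\times R$ with convex fibers over $Y$. Since
$2n>n+p+q$, Lemma \ref{leray} gives $\Hc^{2n}(X)=0$. Thus $a^n\cup\xi$
vanishes on $X$ for all $\xi\in\Hc^n(R)$. Denote by
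$\pi\colon\Pj(E)\to M$ the projection. By \eqref{rad}, the map
$(\Theta,H\circ\pi\circ\kappa)$ takes $\tilde P$ into $X$, and so
$$
\kappa^*(a^n\cup\pi^*H^*\xi)=0.
$$
Now $\kappa^*$ is injective because $\kappa$ has degree one, and the
Leray--Hirsch theorem gives $H^*\xi=0$. As $R$ is a polyhedron, this is
$(ii)$.\qed

\section{The examples}

In this section we show that the rigidity is lost at the critical
dimension. The main point is to find a smooth doubly periodic surface
with an infinitesimal bending that on a large scale is a dilation. With
creases allowed, expansions in all directions are familiar from the Miura
fold; see \cite{NW} for bendings of periodic surfaces. Our smooth example
combines the classical formulas of Lelieuvre \cite{Ei} with two closed
curves that have no parallel tangents, in the spirit of the skew loops of
Segre (see \cite{GS}).

\begin{proposition}\label{example}
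There is an analytic immersion $f\colon\R^2\to\R^3$, which is the sum of
an injective linear map and a periodic map, with an infinitesimal bending
$\tau$ such that $f-\tau$ is periodic.
\end{proposition}

\begin{proof}
Define curves $a$ and $b$ in $\R^3$ by
\begin{align*}
a'(u)&=(1-\tfrac12\cos3u)(\cos u,\ \sin u,\ \tfrac14+\cos3u),\\
b'(v)&=(1+\tfrac12\cos2v)(\cos v,\ \sin v,\ \cos3v).
\end{align*}
Both derivatives have mean zero, so the curves are $2\pi$-periodic. If
$a'(u)$ and $b'(v)$ were parallel, the first two coordinates would give
$v\equiv u$ modulo $\pi$. Then $b'(v)$ would be a multiple of
$(\cos u,\sin u,\cos3u)$, which is not parallel to $a'(u)$. Hence
$a'(u)$ and $b'(v)$ are always linearly independent.

The vectors
$$
A=\int_0^{2\pi}a\times a'\,du\quad\mbox{and}\quad
B=\int_0^{2\pi}b\times b'\,dv
$$
are also linearly independent. In fact, $A$ is invariant under the
rotation by $2\pi/3$ about the third axis, so it lies on that axis. It is
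nonzero because $a$ projects onto a closed convex curve in the plane of
the first two coordinates. On the other hand,
$$
b_2'=\tfrac34\sin v+\tfrac14\sin3v,\qquad
b_3=\tfrac14\sin v+\tfrac13\sin3v+\tfrac1{20}\sin5v+\mbox{const},
$$
so the first coordinate of $B$ is $-2\int_0^{2\pi} b_3b_2'\,dv=-13\pi/24$.

The coordinates of $a'$ are linearly independent functions, and so are
those of $b'$. Hence there are trigonometric polynomials $\alpha(u)$ and
$\beta(v)$ with
$$
2\int_0^{2\pi}\alpha a'\,du=A\quad\mbox{and}\quad
2\int_0^{2\pi}\beta b'\,dv=B.
$$
Set $\nu=a(u)+b(v)$ and $\lambda=1+\epsilon(\alpha(u)+\beta(v))$. Since
$\nu_{uv}=0$ and $\lambda_{uv}=0$, the equations
\begin{align*}
f_u&=\lambda\nu_u-\lambda_u\nu,& f_v&=-\lambda\nu_v+\lambda_v\nu,\\
\tau_u&=\epsilon\,\nu\times\nu_u,&\tau_v&=-\epsilon\,\nu\times\nu_v
\end{align*}
are integrable on $\R^2$. We have $\<f_u,\tau_u\>=0=\<f_v,\tau_v\>$ and
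$$
\<f_u,\tau_v\>+\<f_v,\tau_u\>
=-\epsilon\lambda\big(\det(\nu,\nu_v,\nu_u)+\det(\nu,\nu_u,\nu_v)\big)=0.
$$
As $\epsilon\to0$ the pair $(f_u,f_v)$ tends uniformly to $(a',-b')$.
Thus, for small $\epsilon>0$, the map $f$ is an immersion and $\tau$ is
an infinitesimal bending of it. Finally, integration by parts shows that
both $f$ and $\tau$ increase by $\epsilon A$ when $u$ increases by
$2\pi$, and by $-\epsilon B$ when $v$ increases by $2\pi$.
\end{proof}

\noindent\emph{Proof of Theorem \ref{sharp}:}
Exchanging the two immersions if necessary, assume $p\leq q$. Take the
product of $p$ copies of the pair $(f+\tau,f-\tau)$ given by Proposition
\ref{example}, of $q-p$ copies of the pair of curves $t$ and
$(\cos t,\sin t)$, and of $n-p-q$ copies of the pair $(t,t)$. This is an
isometric pair $h$ of $\R^n$ in codimensions $(p,q)$. The pairs $h(jx)/j$
converge uniformly to a linear map for which $S$ is positive semidefinite
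of rank $p+q$. If $n=p+q$, then the second immersion is periodic and the
first has injective linear part, which gives equality in Corollary
\ref{tori}. For infinitesimal bendings, take the product of $p$ copies of
$(f,\tau)$ and $n-2p$ copies of $(t,0)$.\qed

\begin{remark}{\em
In view of the proof of Theorem \ref{limit}, these examples also show
that Theorem \ref{main} fails for $k=p+q$.
}\end{remark}

\section{Nonflat ambient spaces}

Theorem \ref{general} places no restriction on the signature of $V$, and
this gives the following statement.
\medskip

\noindent\emph{Part $(i)$ of Theorem \ref{fill} holds if both ambient
spaces are hyperbolic spaces of curvature $-1$. It also holds if both are
unit spheres, for balls of radius less than $\pi/2$.}
\medskip

Regard the two ambient spaces as the usual quadrics in Lorentzian or
Euclidean spaces of dimensions $n+p+1$ and $n+q+1$. Let $V$ be the sum of
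these spaces, with the difference of their inner products. Then $H=(f,g)$
is isotropic of excess $p+q$. A point of $Q(M)$ has the form
$(\bar f,\bar g)$ with $\|\bar f\|=\|\bar g\|$, where
$\|y\|=|\<y,y\>|^{1/2}$.

Suppose that $g(M)$ lies in the closed ball of center $o$ and radius
$\rho$. In the spherical case $\|\bar g\|\geq\<\bar g,o\>\geq\cos\rho>0$.
Then $y=\bar f/\|\bar f\|$ is well defined and
$$
\int\cos d(y,f)\,d\mu=\|\bar f\|\geq\cos\rho.
$$
In the hyperbolic case $\bar f$ and $\bar g$ are timelike, and the
reversed Cauchy--Schwarz inequality gives
$\|\bar g\|\leq-\<\bar g,o\>\leq\cosh\rho$. With $y$ as before,
$$
\int\cosh d(y,f)\,d\mu=\|\bar f\|\leq\cosh\rho.
$$
In both cases $(\bar f,\bar g)\mapsto y$ maps $Q(M)$ continuously into
the closed $\rho$-neighborhood of $f(M)$, and its composition with $H$ is
$f$. Theorem \ref{general} gives $\FillRad(f)\leq\rho$.

\begin{thebibliography}{99}

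\bibitem{BM} E. Bierstone and P. Milman, \emph{Canonical
desingularization in characteristic zero by blowing up the maximum strata
of a local invariant}, Invent. Math. 128 (1997), 207--302.

\bibitem{Br} G. Bredon, \emph{Sheaf theory}, second edition, Springer,
1997.

\bibitem{CK} S. S. Chern and N. Kuiper, \emph{Some theorems on the
isometric imbedding of compact Riemann manifolds in Euclidean space},
Ann. of Math. 56 (1952), 422--430.

\bibitem{DF} M. Dajczer and L. Florit, \emph{Genuine deformations of
submanifolds}, Comm. Anal. Geom. 12 (2004), 1105--1129.

\bibitem{DG} M. Dajczer and D. Gromoll, \emph{Isometric deformations of
compact Euclidean submanifolds in codimension 2}, Duke Math. J. 79
(1995), 605--618.

\bibitem{DJ} M. Dajczer and M. I. Jimenez, \emph{Genuine infinitesimal
bendings of submanifolds}, arXiv:1904.10409.

\bibitem{DR} M. Dajczer and L. Rodr\'iguez, \emph{Infinitesimal rigidity
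of Euclidean submanifolds}, Ann. Inst. Fourier 40 (1990), 939--949.

\bibitem{Ei} L. P. Eisenhart, \emph{A treatise on the differential
geometry of curves and surfaces}, Ginn, 1909.

\bibitem{Fe} H. Federer, \emph{Geometric measure theory}, Springer, 1969.

\bibitem{FG} L. Florit and F. Guimar\~aes, \emph{Singular genuine
rigidity}, arXiv:1803.06395.

\bibitem{GS} M. Ghomi and B. Solomon, \emph{Skew loops and quadric
surfaces}, Comment. Math. Helv. 77 (2002), 767--782.

\bibitem{Gr} M. Gromov, \emph{Filling Riemannian manifolds},
J. Differential Geom. 18 (1983), 1--147.

\bibitem{Hi} H. Hironaka, \emph{Triangulations of algebraic sets},
Proc. Sympos. Pure Math. 29 (1975), 165--185.

\bibitem{HW} W. Hurewicz and H. Wallman, \emph{Dimension theory},
Princeton University Press, 1941.

\bibitem{Mo} J. D. Moore, \emph{Submanifolds of constant positive
curvature I}, Duke Math. J. 44 (1977), 449--484.

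\bibitem{NW} H. Nassar and A. Weber, \emph{How periodic surfaces bend
without stretching}, arXiv:2511.00223.

\bibitem{Sa} R. Sacksteder, \emph{The rigidity of hypersurfaces},
J. Math. Mech. 11 (1962), 929--940.

\bibitem{Se} B. S\'evennec, \emph{Les douze surfaces de Darboux et la
trialit\'e}, preprint.

\bibitem{To} C. Tompkins, \emph{Isometric embedding of flat manifolds in
Euclidean space}, Duke Math. J. 5 (1939), 58--61.

\bibitem{VWKG} S. C. Venkataramani, T. A. Witten, E. M. Kramer and
R. P. Geroch, \emph{Limitations on the smooth confinement of an
unstretchable manifold}, arXiv:math-ph/0007003.

\bibitem{Za} F. L. Zak, \emph{Tangents and secants of algebraic
varieties}, Transl. Math. Monogr. 127, Amer. Math. Soc., 1993.

\end{thebibliography}
\end{document}
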